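\documentclass[12pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand\X{\mathbf X}
\newcommand\Y{\mathbf Y}
\newcommand\bG{\mathbf G}
\newcommand\x{\mathbf x}
\newcommand\y{\mathbf y}
\newcommand\g{\mathbf g}
\newcommand\bC{\mathbb C}
\newcommand\bR{\mathbb R}
\newcommand\e{\mathbb E}
\newcommand\p{\mathbb P}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cE{\mathcal E}
\newcommand\pto{\stackrel p\rightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
\Large The circular law and universality under\\ concentration of quadratic forms.
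\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Marchenko--Pastur theorem is governed by a weak concentration property for quadratic forms. We prove that this property, with a logarithmic rate, also implies the circular law and the Tao--Vu universality principle. The columns are independent but may have different laws, the entries of a column may be arbitrarily dependent, and any nonrandom matrix of polynomial norm may be added. No density, symmetry or further anti-concentration is assumed. With a polynomial rate, each column may also depend on the previous ones. The main tool is a bound on small singular values that is valid for every random matrix.
\end{abstract}

\begin{center}
{\bf Keywords:} random matrices; the circular law; dependent entries; quadratic forms.
\end{center}

\section{Introduction}

The circular law is the basic limit theorem for non-Hermitian random matrices. It says that the empirical spectral distribution of the $n\times n$ matrix
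\[
n^{-1/2}\X_n,\qquad \X_n=[\x_1,\ldots,\x_n],
\]
converges to the uniform law on the unit disc, under suitable assumptions on the columns $\x_k$ (definitions are given in Section 2).

For i.i.d.\ entries with mean zero and unit variance, it was proved by Tao and Vu \cite{TV}, following Girko \cite{G}, Bai \cite{B}, G\"otze and Tikhomirov \cite{GT}, and others. Tao and Vu also proved a universality principle: when a nonrandom matrix is added, the spectral distribution is asymptotically the same as for Gaussian entries. For independent entries that are sparse, small, or not identically distributed, see \cite{BH}, \cite{HS}, \cite{RT}, \cite{SSS}, \cite{W}.

For singular values, independence within a column is not needed. The Marchenko--Pastur (MP) theorem holds once the quadratic forms $\x_k^*A\x_k$ with $\|A\|\le1$ stay within $o(n)$ of $\tr A$ with high probability (see \cite{BZ}, \cite{Y}). Yaskov \cite{Y} showed that, for isotropic vectors, this property is equivalent to the validity of the MP theorem for all projections of the sample. He also obtained universality for heterogeneous columns that may depend on their predecessors. Quantitative forms of the property are now known to give local laws and Tracy--Widom fluctuations (see \cite{CL}, \cite{FMPW}).

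For eigenvalues, dependence has been treated model by model. Examples are Markov matrices \cite{BCC}, log-concave distributions \cite{A1}, \cite{A2}, \cite{AC}, rows with a given sum \cite{LLY}, \cite{NV}, exchangeable entries \cite{ACW}, rows subject to geometric conditions \cite{CP}, correlated entries with conditional densities \cite{AK}, and regular digraphs \cite{HH}. The difficulty is that Girko's Hermitization method needs control of the smallest singular values of $n^{-1/2}\X_n-zI_n$ (see \cite{BC}). This control usually comes from a density, a symmetry, or Littlewood--Offord theory. Concentration of quadratic forms provides none of these. It is compatible with columns that take only $O(n^2)$ values, and with $\X_n$ having corank $n^{0.99}$ almost surely.

We prove that concentration of quadratic forms, with a logarithmic rate, is nevertheless sufficient for the circular law and for the universality principle (Theorems \ref{t1} and \ref{t2}). In the setting of \cite{Y}, the condition is necessary up to the logarithmic factors. A second version covers columns that depend on the past, and in particular martingale difference entries. We also prove a bound on small singular values that assumes no independence at all (Theorem \ref{t3}). It justifies Hermitization whenever a typical column, given the others, is unlikely to be close to a subspace of almost proportional codimension (Theorem \ref{t4}). Our limit theorems give convergence in probability. We do not know whether the logarithmic factors can be removed.

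The idea is as follows. Suppose that a column of $\Y-zI_n$ is very close to the span of some other columns, at a random point $z$. Minors are polynomials in $z$, so the same holds throughout a small disc around $z$. The normal vectors to the span then provide approximate eigenvectors of $\Y^*$ for a continuum of eigenvalues, and such vectors cannot stay near a space of small dimension. Thus one approximate linear relation for the column forces very many of them, and this is excluded by concentration.

Several ingredients are borrowed. Singular values are related to distances as in \cite{RV} and \cite{TV}. Exposing the last columns one at a time, while admitting smaller and smaller singular values, is inspired by \cite{SSS}. A random shift of $z$ is used for smoothing in \cite{GT}. Counting small singular values through a lower bound on a determinant is in the spirit of \cite{CS}. Columns are replaced by Gaussian ones using Lindeberg's method, as in \cite{Y}.

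Section 2 lists the assumptions and gives examples. Section 3 states the results, and Section 4 proves them. Auxiliary statements are proved in the Appendices.

\section{Preliminaries and notation}

Vectors and matrices are complex unless stated otherwise, and all projections are orthogonal. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm, $e_1,\ldots,e_n$ for the standard basis, and $P_\Lambda$ for the projection onto a subspace $\Lambda$. Put $[n]=\{1,\ldots,n\}$ and $\log^\pm x=\max\{\pm\log x,0\}$. The letter $C$ denotes constants that may change from line to line.

An $n\times m$ matrix $A$ with $m\le n$ has singular values $s_1(A)\ge\ldots\ge s_m(A)$. Let $N(A,\eta)$ be the number of those not exceeding $\eta$. For an $n\times n$ matrix $A$ with eigenvalues $\lambda_1,\ldots,\lambda_n$, let
\[
\mu_A=\frac1n\sum_{j=1}^n\delta_{\lambda_j}\quad\text{and}\quad \nu_A=\frac1n\sum_{j=1}^n\delta_{s_j(A)}.
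\]
The uniform law on the unit disc is denoted by $\mu_\circ$.

For each $n$, let $\X_n$ be an $n\times n$ random matrix with columns $\x_1,\ldots,\x_n$, and let $\cF_k=\sigma(\x_1,\ldots,\x_k)$. Let $\Sigma_1,\ldots,\Sigma_n$ be nonrandom Hermitian matrices, also depending on $n$, with eigenvalues in $[1/K,K]$ for a fixed $K\ge1$. Put
\[
R_k(A)=|\x_k^*A\x_k-\tr(\Sigma_kA)|.
\]
When the columns are i.i.d.\ and real, and $\Sigma_k=I_n$, the weak concentration property of \cite{Y} reads as follows.

\medskip
$(\mathrm A1)$ $R_1(A_n)/n\pto0$ for every sequence of real symmetric positive semi-definite matrices $A_n$ with $\|A_n\|\le1$.
\medskip

We use two quantitative versions of it. Neither requires identically distributed columns.

\medskip
$(\mathrm B1)$ The columns are independent, $\p(\max_k\|\x_k\|\le n^K)\to1$, and, for every $\varepsilon>0$,
\[
\frac1n\sum_{k=1}^n\sup_A\p\Big(R_k(A)>\frac{\varepsilon n}{\log^3n}\Big)=o\Big(\frac1{\log^2n}\Big),
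\]
where $A$ ranges over Hermitian positive semi-definite matrices with $\|A\|\le1$.

\medskip
$(\mathrm B2)$ There is $\kappa>0$ such that, for every $\varepsilon>0$ and some $C_\varepsilon<\infty$,
\[
\p(R_k(\Pi)>\varepsilon d)\le C_\varepsilon d^{-1-\kappa}
\]
for all $n$, all $k,d\in[n]$, and all $\cF_{k-1}$-measurable projections $\Pi$ of rank at most $d$.
\medskip

Two examples follow. Both propositions of this section are proved in Appendix A.

\begin{proposition}\label{p1}
Let $\X_n$ have real entries $X_{jk}$, and let $\Sigma_k=I_n$.

{\rm(a)} Suppose that the columns are independent, the entries of each column are $4$-wise independent with mean zero and unit variance, and $\max_{j,k}\e X_{jk}^4=o(n/\log^8n)$. Then $(\mathrm B1)$ holds.

{\rm(b)} Order the entries column by column. Suppose that, given the preceding entries, each entry a.s.\ has mean zero, unit variance, and absolute moment of order $4+\gamma$ at most $L$, where $\gamma,L>0$ are fixed. Then $(\mathrm B2)$ holds.
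\end{proposition}

Now let $\Y$ be an arbitrary $n\times n$ random matrix with columns $\y_1,\ldots,\y_n$. For $0<d\le n$ and $r>0$, define
\[
Q_\Y(d,r)=\frac1n\sum_{i=1}^n\sup_{\Pi,a}\p\big(\|\Pi(\y_i-a)\|\le r\big).
\]
In the $i$-th supremum, $\Pi$ is a projection of rank at least $d$, $a$ is a vector, and both are measurable functions of $(\y_j)_{j\ne i}$. Thus $Q_\Y$ is the best chance of predicting $d$ orthonormal coordinates of a typical column from the other columns. For a sequence of random matrices $\Y_n$, consider the following assumption.

\medskip
$(\mathrm B3)$ $\e\|\Y_n\|_{\rm HS}^2=O(n)$ and, for some $K\ge1$, we have $Q_{\Y_n}(\delta n,\delta^K)=o(1/\log^2n)$ uniformly in $\delta\in[1/\log^4n,1/2]$.
\medskip

It holds as soon as no entry is almost determined by the remaining ones.

\begin{proposition}\label{p2}
Let $\X_n$ be real with $\e\|\X_n\|_{\rm HS}^2=O(n^2)$. Suppose there is $c>0$ such that the conditional law of each entry, given all other entries, a.s.\ assigns mass at most $1-c$ to every closed interval of length $2c$. Then $(\mathrm B3)$ holds for $\Y_n=H_n+n^{-1/2}\X_n$, where $H_n$ is any nonrandom matrix with $\|H_n\|_{\rm HS}^2=O(n)$.
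\end{proposition}

Lastly, we define the analogue of property $(\mathrm{MP})$ of \cite{Y}. Let the columns of $\X_n$ be i.i.d., real and isotropic, i.e.\ $\e\x_1\x_1^\top=I_n$. We say that $(\mathrm{CL})$ holds if
\begin{quote}
the empirical spectral distribution of $q^{-1/2}[U\x_1,\ldots,U\x_q]$ converges weakly to $\mu_\circ$ in probability whenever $n/2\le q=q(n)\le n$ and $U=U(n)$ is a nonrandom real $q\times n$ matrix with $UU^\top=I_q$.
\end{quote}

\section{Main results}

We begin with the circular law.

\begin{theorem}\label{t1}
Let $\Sigma_k=I_n$ for all $k$. If $(\mathrm B1)$ or $(\mathrm B2)$ holds, then $\mu_{n^{-1/2}\X_n}$ converges weakly to $\mu_\circ$ in probability. If the columns are i.i.d., real and isotropic, then
\[
(\mathrm B1)\ \Longrightarrow\ (\mathrm{CL})\ \Longrightarrow\ (\mathrm A1).
\]
\end{theorem}

The sufficiency part is a special case of our main result. Let $\bG_n$ have independent centred, circularly symmetric complex Gaussian columns $\g_k$ with $\e\g_k\g_k^*=\Sigma_k$.

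\begin{theorem}\label{t2}
Let $(\mathrm B1)$ or $(\mathrm B2)$ hold. Let $H_n$ be nonrandom $n\times n$ matrices with $\|H_n\|\le n^K$, and let $n^{-K}\le\sigma_n\le1$. Then, for every continuous compactly supported function $f$ on $\bC$,
\[
\int f\,d\mu_{H_n+\sigma_n\X_n}-\int f\,d\mu_{H_n+\sigma_n\bG_n}\pto0 .
\]
\end{theorem}

The choice $\sigma_n=n^{-1/2}$ is the scaling of the universality principle in \cite{TV}. Smaller $\sigma_n$ correspond to small random perturbations of an arbitrary non-normal matrix.

Under $(\mathrm B1)$, we deduce Theorem \ref{t2} from an inequality that holds for every random matrix.

\begin{theorem}\label{t3}
Let $\Y$ be an $n\times n$ random matrix, $d\in[n-1]$, and $h\ge\log n$. Let $\zeta$ be independent of $\Y$ and uniform on $\{|z|\le R\}$, where $1\le R\le e^h$. Then
\[
\e\Big[I(\|\Y\|\le e^h)\sum_{j=1}^n\log^+\frac{e^{-2h}}{s_j(\Y-\zeta I_n)}\Big]\le C\,h\log n\,\big(hd+nQ_\Y(d,e^{-h})\big),
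\]
where $C$ is an absolute constant.
\end{theorem}

It follows that, under $(\mathrm B3)$, the limiting singular value distributions of the shifts determine the limiting spectral distribution.

\begin{theorem}\label{t4}
Let $(\mathrm B3)$ hold. Suppose that, for almost every $z\in\bC$, $\nu_{\Y_n-zI_n}$ converges weakly in probability to a nonrandom law $\nu_z$. Then $u(z)=\int\log s\,\nu_z(ds)$ is locally integrable, $\mu=\Delta u/(2\pi)$ is a probability measure, and $\mu_{\Y_n}$ converges weakly to $\mu$ in probability.
\end{theorem}

\begin{remark}{\normalfont
Theorem \ref{t3} with $h=\log n$ is sharp up to logarithmic factors. Let $\Y$ be the direct sum of a nilpotent Jordan block of size $m<n/2$ and a Gaussian matrix with independent entries of variance $1/n$. Then $nQ_\Y(2m,1/n)=O(m)$. On the other hand, $s_n(\Y-zI_n)\le|z|^m$, so for $R=1$ and $m/\log n\to\infty$ the left-hand side is at least of order $m$.

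Also, $(\mathrm B2)$ cannot be replaced by an average over $k$, although an average suffices for singular values (Lemma 3.6 in \cite{Y}). Let the first $n-1$ columns be Gaussian. The cofactors of the last column of $\X_n-zI_n$ then a.s.\ form a basis of the polynomials of degree less than $n$. Hence $\x_n$ can be chosen to make $\X_n$ nilpotent.}
\end{remark}

All these results rest on a deterministic lemma. For an $n\times n$ matrix $\Y$ and $T\subseteq[n]$, let $M_T(z)$ be the matrix with columns $\y_j-ze_j$, $j\in T$, and put
\[
D_{i,T}(z)=\dist\big(\y_i-ze_i,\ \mathrm{span}\{\y_j-ze_j:\ j\in T\setminus\{i\}\}\big),\qquad i\in[n].
\]

\begin{lemma}\label{ml}
Let $n\ge2$, $h\ge\log n$, $\|\Y\|\le e^h$, and $T\subseteq[n]$. There is a set $\cE(\Y,T)\subset\bC$ of area at most $Cn^{-13}$ such that the following holds for all $z\notin\cE(\Y,T)$ with $|z|\le e^h$ and all $t\ge10h$.

{\rm(a)} $N(M_T(z),e^{-t})\le (128h/t)\,\big|\{i\in T:\ D_{i,T}(z)\le e^{-t/2}\}\big|$.

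{\rm(b)} The set $J=\{i\notin T:\ D_{i,T}(z)\le e^{-t}\}$ satisfies
\[
|J|\le\frac{128h}t\dim\Lambda\qquad\text{and}\qquad\|P_\Lambda(\y_i-a_i)\|\le e^{-h}\quad\text{for all }i\in J.
\]
Here the subspace $\Lambda$ and the vectors $a_i$, $i\notin T$, are Borel functions of $t$, $z$ and $(\y_j)_{j\in T}$ only.
\end{lemma}

\section{Proofs}

The Facts cited below are collected in Appendix C. When a random point $\zeta$ is given, $M_T$ and $D_{i,T}$ stand for $M_T(\zeta)$ and $D_{i,T}(\zeta)$, and
\[
\Psi_T(t)=\tfrac12\log\det\big(M_T^*M_T+e^{-2t}I_{|T|}\big),\qquad 0\le t\le\infty .
\]
The $T\times T$ minor of $M_T(z)$ is a nonzero polynomial in $z$, so $M_T$ has full column rank a.s. If $\|\Y\|\le e^h$, $|\zeta|\le e^h$ and $i\notin T$, then Fact 1 gives
\begin{equation}\label{step}
-\min\{t,\log^-D_{i,T}\}\le\Psi_{T\cup\{i\}}(t)-\Psi_T(t)\le3h .
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{t1}.} The first claim follows from Theorem \ref{t2} with $H_n=0$ and $\sigma_n=n^{-1/2}$, and from the circular law for complex Gaussian matrices (see \cite{BC}). For i.i.d.\ isotropic columns, $(\mathrm B1)$ passes to the vectors $U\x_k$ (with a larger $K$), because $q\ge n/2$, $\|U^\top AU\|=\|A\|$ and $\tr(U^\top AU)=\tr A$. The first claim holds along any sequence of dimensions tending to infinity, so $(\mathrm B1)$ implies $(\mathrm{CL})$.

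Now assume $(\mathrm{CL})$. Fix $q$ and $U$ as in its definition, and put $w_k=q^{-1/2}U\x_k$, so that $\e w_kw_k^\top=I_q/q$. We claim that $\e\|w_1\|\to1$. If not, then $\e\|w_1\|\le\alpha<1$ along a subsequence.

Fix $\varepsilon\in(0,1/2)$ and let $m=\lceil(1-\varepsilon)q\rceil$. The expected distance from $w_k$ to a fixed $j$-dimensional subspace is at most $\min\{\alpha,\sqrt{1-j/q}\}$. The volume spanned by $m$ vectors is the product of their successive distances. Hence, by Fact 2, the $m$ eigenvalues of $[w_1,\ldots,w_q]$ of largest modulus satisfy
\[
\e|\lambda_1\cdots\lambda_m|\le\binom qm\prod_{j=0}^{m-1}\min\big\{\alpha,\sqrt{1-j/q}\big\}.
\]
Under $\mu_\circ$, $|\lambda|^2$ is uniform on $[0,1]$. So $(\mathrm{CL})$ gives, with probability tending to one,
\[
\frac1q\log|\lambda_1\cdots\lambda_m|\ge\int_\varepsilon^1\log\sqrt v\,dv-o(1).
\]
By Markov's inequality, these two bounds imply
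\[
\int_\varepsilon^1\log^+(\sqrt v/\alpha)\,dv\le-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon).
\]
This is false for small $\varepsilon$, which proves the claim.

It follows that $\e(\|w_1\|-1)^2=2-2\e\|w_1\|\to0$. Thus $R_1(\Pi_n)/n\pto0$ for all real projections $\Pi_n$ of rank at least $n/2$. The same holds for all ranks, since $R_1(\Pi)\le R_1(I_n)+R_1(I_n-\Pi)$. By Proposition 2.1 in \cite{Y}, for isotropic vectors this statement about projections is equivalent to $(\mathrm A1)$. Q.e.d.

\medskip
\noindent{\bf Proof of Theorem \ref{t2}.} We first take $\bG_n$ independent of $\X_n$. Let $A$ be positive semi-definite with $\|A\|\le1$. Then $\g_k^*A\g_k$ is a weighted sum of independent exponential variables, and its fourth central moment is at most $CK^4(\mathrm{rank}\,A)^2$. Hence $\bG_n$ satisfies both $(\mathrm B1)$ and $(\mathrm B2)$. In $(\mathrm B2)$ we may assume $\kappa\le1$.

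Let $\Omega$ be the event that all $\|\x_k\|$ and $\|\g_k\|$ are at most $n^K$. Then $\p(\Omega)\to1$; under $(\mathrm B2)$, take $\Pi=I_n$ to see this. For $0\le k\le n$, put
\[
\Y^{(k)}=H_n+\sigma_n[\x_1,\ldots,\x_k,\g_{k+1},\ldots,\g_n].
\]
Let $h=(K+2)\log n$, so that $\|\Y^{(k)}\|\le e^h$ on $\Omega$. Fix $R\ge1$, and let $\zeta$ be uniform on $\{|z|\le R\}$ and independent of everything else. A superscript $(k)$ will indicate that a quantity is built from $\Y^{(k)}$. Put $L^{(k)}=\log|\det(\Y^{(k)}-\zeta I_n)|$. By Fact 4 and uniform approximation of $f$ by smooth functions, it suffices to show that
\begin{equation}\label{goal}
\e I(\Omega)|L^{(n)}-L^{(0)}|=o(n).
\end{equation}
We use the following lemma, proved in Appendix B.

\begin{lemma}\label{l1}
Let $B$ be positive semi-definite with $\|B\|\le1$ and $\tr B\ge d$. Let $b\in\bC^n$, and let $v$ be a unit vector such that $Bb$ is a multiple of $v$. If $K/d\le\varepsilon\le1/(16K)$, $R_k(B)\le\varepsilon d$ and $R_k(vv^*)\le\varepsilon d$, then
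\[
\bigg|\frac{(\x_k+b)^*B(\x_k+b)}{\tr(\Sigma_kB)+b^*Bb}-1\bigg|\le2\sqrt{K\varepsilon}\le\frac12 .
\]
In particular, $(\x_k+b)^*B(\x_k+b)\ge d/(2K)$. The same holds with $\g_k$ in place of $\x_k$.
\end{lemma}

For $d$ and $t$ to be chosen, let $T=[n-d]$ and $\Delta_k=\Psi_T^{(k)}(t)-\Psi_T^{(k-1)}(t)$, $k\in T$. Then
\begin{equation}\label{sum}
\Psi_T^{(n)}(t)-\Psi_T^{(0)}(t)=\sum_{k\in T}\Delta_k .
\end{equation}
By Fact 1, with $b_k=(H_n-\zeta I_n)e_k/\sigma_n$,
\begin{equation}\label{swap}
\Delta_k=\frac12\log\frac{e^{-2t}+\sigma_n^2(\x_k+b_k)^*B_k(\x_k+b_k)}{e^{-2t}+\sigma_n^2(\g_k+b_k)^*B_k(\g_k+b_k)} .
\end{equation}
Here $B_k$ is a function of $\zeta$, $(\x_j)_{j<k}$ and $(\g_j)_{j>k}$. It is positive semi-definite, with $\|B_k\|\le1$ and $\tr B_k\ge d+1$. If $t=\infty$, it is a.s.\ a projection of rank $d+1$.

\smallskip
{\it Case 1: $(\mathrm B1)$ holds.} By a diagonal argument, we can choose integers $d=d(n)$ with $n/\log^4n\le d=o(n/\log^3n)$ such that
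\begin{equation}\label{diag}
\frac1n\sum_{k=1}^n\sup_A\p(R_k(A)>\varepsilon d)=o(1/\log^2n)\quad\text{for every }\varepsilon>0 .
\end{equation}
This relation also holds for the Gaussian columns. For large $n$ we have $\sigma_n^2/(2K)>e^{-2h}$. So the last part of Lemma \ref{l1} and the independence of the columns give $Q_\Y(d,e^{-h})=o(1/\log^2n)$ for $\Y=\Y^{(n)}$ and $\Y=\Y^{(0)}$. For both matrices, the bound of Theorem \ref{t3} is therefore $o(n)$.

Take $t=3h$. For $s>0$,
\[
0\le\tfrac12\log(s^2+e^{-6h})-\log s\le\log^+(e^{-2h}/s)+e^{-2h}.
\]
Moreover, $|\Psi_{[n]}(3h)-\Psi_T(3h)|\le3hd$ on $\Omega$, by \eqref{step}. Hence
\[
\e I(\Omega)|L^{(k)}-\Psi_T^{(k)}(3h)|=o(n)\quad\text{for }k=0\text{ and }k=n .
\]
On $\Omega$ we always have $|\Delta_k|\le6h$. By \eqref{swap}, $|\Delta_k|\le C\sqrt\varepsilon$ whenever Lemma \ref{l1} applies to both $\x_k$ and $\g_k$. Thus \eqref{diag} yields
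\[
\frac1n\sum_{k\in T}\e I(\Omega)|\Delta_k|\le C\sqrt\varepsilon+o(h/\log^2n)
\]
for every small fixed $\varepsilon>0$. Together with \eqref{sum}, this proves \eqref{goal}.

\smallskip
{\it Case 2: $(\mathrm B2)$ holds.} Take $d=\lceil\sqrt n\,\rceil$ and $t=\infty$. We need the following $2n$ distances $D_{k,S}$:
\begin{itemize}
\item[(i)] those with $k\in T$ and $S=T\setminus\{k\}$, built from $\Y^{(k)}$ or $\Y^{(k-1)}$;
\item[(ii)] those with $k\notin T$ and $S=[k-1]$, built from $\Y^{(n)}$ or $\Y^{(0)}$.
\end{itemize}
In each case the columns indexed by $S$ are functions of $(\x_j)_{j<k}$ and $(\g_j)_{j\ne k}$. Let $\cG$ be the event that $\Omega$ occurs and $\zeta$ avoids the $2n$ corresponding sets $\cE(\cdot,S)$. Then $\p(\Omega\setminus\cG)\le Cn^{-12}$. By Fact 4 and the Cauchy--Schwarz inequality, it is enough to prove \eqref{goal} with $\cG$ in place of $\Omega$.

Fix one of these distances $D=D_{k,S}$. Let $\y_k$ be the $k$-th column of the matrix in question, and put $l=n-|S|\ge1$. Suppose that a projection $\Pi$ and a vector $a$ are functions of $\zeta$, $(\x_j)_{j<k}$ and $(\g_j)_{j\ne k}$. Then
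\begin{equation}\label{sb}
\p\big(\mathrm{rank}\,\Pi\ge m,\ \|\Pi(\y_k-a)\|\le e^{-h}\big)\le Cm^{-1-\kappa},\qquad m=1,2,\ldots
\end{equation}
For $m\ge16K^2$, this follows by passing to a subprojection of rank $m$ and using Lemma \ref{l1} with $\varepsilon=1/(16K)$. Assumption $(\mathrm B2)$ is applied conditionally on $(\zeta,\bG_n)$, or on $(\zeta,\X_n,(\g_j)_{j\ne k})$ if $\y_k$ is a Gaussian column. For smaller $m$, \eqref{sb} holds after increasing $C$.

Apply \eqref{sb} in two ways. First, take $a=\zeta e_k$ and the projection onto the orthogonal complement of the range of $M_S$, which has rank $l$. Second, for $s\ge10h$, take $P_\Lambda$ and $a_k$ from Lemma \ref{ml}(b) at level $s$. On $\cG\cap\{D\le e^{-s}\}$ we have $k\in J$, and so $\dim\Lambda\ge s/(128h)$. The two bounds give
\[
\p(\cG,\ D\le e^{-s})\le C\max\{l,s/h\}^{-1-\kappa},\qquad s\ge h .
\]
Integrating over $s$, we obtain
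\begin{equation}\label{tail}
\e I(\cG)\log^+(e^{-h}/D)\le Chl^{-\kappa}.
\end{equation}
Note also that $|\log D|\le2h+\log^+(e^{-h}/D)$ on $\cG$.

For $k=0$ and $k=n$, the difference $L^{(k)}-\Psi_T^{(k)}(\infty)$ is the sum of the logarithms of $d$ distances of type (ii). By \eqref{tail},
\[
\e I(\cG)|L^{(k)}-\Psi^{(k)}_T(\infty)|\le Chd=o(n).
\]
Each $\Delta_k$ is the difference of the logarithms of two distances of type (i), for which $l=d+1$. By \eqref{swap}, Lemma \ref{l1} and $(\mathrm B2)$, we have $|\Delta_k|\le C\sqrt\varepsilon$ outside an event of probability $O(d^{-1-\kappa})$. Using \eqref{tail} on that event, we get
\[
\e I(\cG)|\Delta_k|\le C\sqrt\varepsilon+O(hd^{-\kappa})=C\sqrt\varepsilon+o(1)
\]
uniformly in $k$, for every small fixed $\varepsilon>0$. Now \eqref{sum} gives \eqref{goal}.

\smallskip
Finally, the two integrals in the theorem are bounded and independent, and their difference tends to zero in probability. Hence their variances and the difference of their means tend to zero. So the conclusion holds for any coupling of $\X_n$ and $\bG_n$. Q.e.d.

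\medskip
\noindent{\bf Proof of Theorem \ref{t3}.} Write $Q=Q_\Y(d,e^{-h})$, $\Omega=\{\|\Y\|\le e^h\}$ and $\tau=40h$. Let $W$ be the sum over $j$ in the statement. Then
\begin{equation}\label{W}
W\le\tau N(M_{[n]},e^{-2h})+\Psi_{[n]}(\tau)-\Psi_{[n]}(\infty).
\end{equation}
The first term is handled by the next lemma, proved in Appendix B.

\begin{lemma}\label{l2}
For all $z\in\bC$, $0<d\le n$ and $\eta,r>0$,
\[
\e N(\Y-zI_n,\eta)\le d+2nQ_\Y(d,r)+4n\eta^2/r^2 .
\]
\end{lemma}

Taking $\eta=e^{-2h}$ and $r=e^{-h}$, we see that the first term in \eqref{W} has mean at most $Ch(d+nQ)$.

Let $(i_1,\ldots,i_n)$ be a uniformly random ordering of $[n]$, independent of $(\Y,\zeta)$. Put
\[
T_k=[n]\setminus\{i_1,\ldots,i_k\}\quad\text{and}\quad p_k(t)=\p(\Omega,\ D_{i_k,T_k}\le e^{-t}).
\]
We claim that, for $t\ge10h$,
\begin{equation}\label{pk}
p_k(t)\le Q+\frac{128hd}{kt}+Cn^{-13}\quad\text{for all }k,\qquad\quad p_k(t)\le Q\quad\text{for }k\ge d .
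\end{equation}
The second bound is immediate from the definition of $Q$, since the range of $M_{T_k}$ has codimension at least $k$ and $i_k$ is uniform on $[n]$. For the first, fix $T$ with $|T|=n-k$. On $\Omega\cap\{\zeta\notin\cE(\Y,T)\}$, Lemma \ref{ml}(b) gives
\[
|J|\le\frac{128hd}t+\sum_{i\notin T}I\big(\dim\Lambda\ge d,\ \|P_\Lambda(\y_i-a_i)\|\le e^{-h}\big).
\]
Given $\zeta$, both $\Lambda$ and $a_i$ are functions of $(\y_j)_{j\in T}$. So the mean of the $i$-th indicator is at most the $i$-th supremum in the definition of $Q$. Taking expectations, dividing by $k$ and averaging over $T$ proves \eqref{pk}.

We now pass from $\Psi_{T_d}(\tau)$ to $\Psi_{[n]}(\infty)$ by alternately raising the level $t$ and restoring a column. Put
\[
t_{d+1}=\tau,\qquad t_k=\max\{\tau,n/k\}\quad(1\le k\le d),\qquad t_0=\infty .
\]
By \eqref{step}, $\Psi_{[n]}(\tau)\le\Psi_{T_d}(\tau)+3hd$ on $\Omega$. Also, $\Psi_{T_d}(\tau)-\Psi_{[n]}(\infty)=W_1+W_2$, where
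\[
W_1=\sum_{k=1}^d\big(\Psi_{T_k}(t_k)-\Psi_{T_{k-1}}(t_k)\big),\qquad W_2=\sum_{k=0}^d\big(\Psi_{T_k}(t_{k+1})-\Psi_{T_k}(t_k)\big).
\]
Let $\cG$ be the event that $\Omega$ occurs and $\zeta\notin\cE(\Y,T_k)$ for all $0\le k\le d$.

By \eqref{step} and \eqref{pk},
\begin{align*}
\e I(\cG)W_1&\le\sum_{k=1}^d\Big(\tau+\int_\tau^{t_k}p_k(t)\,dt\Big)\le d\tau+\sum_{k=1}^d\frac{nQ+128hd\log n+C}k\\
&\le C\log n\,(nQ+hd\log n).
\end{align*}

To bound $W_2$, note that
\[
-\Psi_T'(t)=\sum_j\frac{e^{-2t}}{s_j(M_T)^2+e^{-2t}}\le N(M_T,e^{-t/2})+ne^{-t}.
\]
Let $t_{k+1}\le t<t_k$. On $\cG$, Lemma \ref{ml}(a) gives
\[
N(M_{T_k},e^{-t/2})\le\frac{256h}t\,\big|\{i\in T_k:\ D_{i,T_k}\le e^{-t/4}\}\big| .
\]
In particular, the left-hand side vanishes for $t>256hn$. Given $T_k$, the index $i_{k+1}$ is uniform on $T_k$. So the mean of the last cardinality, restricted to $\Omega$, is $(n-k)p_{k+1}(t/4)$. Either $k=d$, or $k<d$ and $(k+1)t\ge n$. In both cases \eqref{pk} gives $p_{k+1}(t/4)\le Q+Chd/n$. Therefore
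\[
\e I(\cG)W_2\le ne^{-\tau}+\int_\tau^{256hn}\frac{Ch}t\,(nQ+hd)\,dt\le Ch\log n\,(nQ+hd).
\]
Since $h\ge\log n$, this proves the required bound for $\e I(\cG)W$.

It remains to consider $\Omega\setminus\cG$, which has probability at most $Cn^{-12}$. On $\Omega$, all singular values of $M_{[n]}$ are at most $2e^h$, so $0\le W\le2nh-\log|\det M_{[n]}|$. By Fact 4 and the Cauchy--Schwarz inequality, $\e I(\Omega\setminus\cG)W\le Ch$. Q.e.d.

\medskip
\noindent{\bf Proof of Theorem \ref{t4}.} Fix $R\ge1$, and let $\zeta$ be as in Theorem \ref{t3}. The event $\Omega=\{\|\Y_n\|\le n\}$ has probability tending to one. Define
\[
u_n^\eta(z)=\int\log\max\{s,\eta\}\,\nu_{\Y_n-zI_n}(ds),\qquad u^\eta(z)=\int\log\max\{s,\eta\}\,\nu_z(ds),
\]
and $u_n(z)=n^{-1}\log|\det(\Y_n-zI_n)|$. For $0<\eta\le4^{-K}$,
\[
u_n^\eta(\zeta)-u_n(\zeta)=\frac1n\int_0^\eta N(\Y_n-\zeta I_n,s)\,\frac{ds}s .
\]
Apply Theorem \ref{t3} with $h=\log n$ and $d=\lceil n/\log^4n\rceil$. It shows that the range $s<n^{-2}$ contributes $o(1)$ to the mean of this expression on $\Omega$. For $n^{-2}\le s\le\eta$, apply Lemma \ref{l2} with $d=\delta n$ and $r=\delta^K$, where $\delta=\max\{1/\log^4n,\,s^{1/(2K)}\}$. Uniformly in $s$, this gives
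\[
n^{-1}\e N(\Y_n-\zeta I_n,s)\le5s^{1/(2K)}+o(1/\log^2n).
\]
Hence
\begin{equation}\label{ui}
\varlimsup_{n\to\infty}\e I(\Omega)|u_n^\eta(\zeta)-u_n(\zeta)|\le10K\eta^{1/(2K)} .
\end{equation}

The second moment of $\nu_{\Y_n-zI_n}$ has bounded mean for $|z|\le R$. So the assumed weak convergence gives $\e|u_n^\eta(\zeta)-u^\eta(\zeta)|\to0$ for each $\eta>0$. By \eqref{ui}, the family $u^\eta$ is Cauchy in $L_1(\{|z|\le R\})$ as $\eta\downarrow0$. Its monotone limit $u$ is thus integrable on this disc, and $\e I(\Omega)|u_n(\zeta)-u(\zeta)|\to0$.

By Fact 4, $\int f\,d\mu_{\Y_n}\pto(2\pi)^{-1}\int u\,\Delta f$ for all smooth compactly supported $f$. In particular, $\mu$ is a nonnegative measure. Schur's inequality gives $\e\int|\lambda|^2\,d\mu_{\Y_n}\le\e\|\Y_n\|_{\rm HS}^2/n=O(1)$. So $\mu$ has mass one and the convergence is weak. Q.e.d.

\medskip
\noindent{\bf Proof of Lemma \ref{ml}.} Put $\rho=n^{-10}$. We need two lemmas, both proved in Appendix B. The first says that a polynomial is nearly constant on most discs of radius $\rho$.

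\begin{lemma}\label{l3}
Let $F$ be a nonzero polynomial of degree at most $n$ with coefficients in a complex normed space. Then all $z\in\bC$ outside a set of area $Cn^{-14}$ satisfy
\begin{equation}\label{reg}
F(z)\ne0\quad\text{and}\quad\|F(w)-F(z)\|\le\|F(z)\|/2\quad\text{for }|w-z|\le\rho .
\end{equation}
\end{lemma}

The second says that approximate eigenvectors for a continuum of eigenvalues need many dimensions.

\begin{lemma}\label{l4}
Let $A$ be an $n\times n$ matrix with $\|A\|\le e^h$, $\Lambda$ a subspace of $\bC^n$, and $s\ge1$. Let $E\subseteq\{|w|\le2e^h\}$ have area at least $\rho^2$. Suppose that, for each $w\in E$, there is a subspace of dimension $m$ all of whose unit vectors $v$ satisfy
\[
\|(A-wI_n)v\|\le e^{-s}\quad\text{and}\quad\dist(v,\Lambda)\le e^{-s}.
\]
Then $ms\le16h\dim\Lambda$.
\end{lemma}

Apply Lemma \ref{l3}, with the spectral norm, to the following exterior powers: $\wedge^jM_T(z)$ for $1\le j\le|T|$, and $\wedge^{|S|}M_S(z)$ for the $n$ sets $S$ that differ from $T$ by one element. These are at most $2n$ nonzero polynomials of degree at most $n$. Let $\cE(\Y,T)$ be the set where \eqref{reg} fails for at least one of them. Its area is at most $Cn^{-13}$.

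Fix $z\notin\cE(\Y,T)$ and let $\mathbb D=\{w:|w-z|\le\rho\}$. By Facts 1 and 2, each $s_j(M_T(w))$ and each $D_{i,T}(w)$ is the ratio of the norms of two of these polynomials (we set $\wedge^0=1$). Hence, for all $w\in\mathbb D$, $j\le|T|$ and $i\in[n]$,
\begin{equation}\label{three}
s_j(M_T(w))\le3s_j(M_T(z))\quad\text{and}\quad D_{i,T}(z)/3\le D_{i,T}(w)\le3D_{i,T}(z).
\end{equation}

\smallskip
(a) Let $m=N(M_T(z),e^{-t})$ and $S=\{i\in T:D_{i,T}(z)\le e^{-t/2}\}$. By \eqref{three}, for each $w\in\mathbb D$ there is an $m$-dimensional space of vectors supported on $T$ whose unit vectors $v$ satisfy $\|(\Y-wI_n)v\|\le3e^{-t}$. For such $v$ and $i\in T$,
\[
|v_i|\,D_{i,T}(w)\le\|(\Y-wI_n)v\|.
\]
So $|v_i|\le9e^{-t/2}$ for $i\notin S$. Thus the distance from $v$ to $\mathrm{span}\{e_i:i\in S\}$ is at most $9\sqrt n\,e^{-t/2}\le e^{-t/8}$. Lemma \ref{l4} with $s=t/8$ gives $m\le128h|S|/t$.

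\smallskip
(b) Let $P(w)$ be the projection onto the orthogonal complement of the range of $M_T(w)$. Denote by $\langle\cdot\rangle$ the average over $w\in\mathbb D$, and put $\Gamma=\langle P(w)\rangle$. Let $\Lambda$ be the span of the eigenvectors of $\Gamma$ with eigenvalues at least $e^{-t/2}$. Let $\Gamma^+$ be the inverse of $\Gamma$ on $\Lambda$ and zero on $\Lambda^\perp$, and set
\[
a_i=\Gamma^+\langle wP(w)e_i\rangle .
\]
These objects depend only on $t$, $z$ and $(\y_j)_{j\in T}$.

If $i\in J$, then \eqref{three} gives
\begin{equation}\label{small}
\|P(w)(\y_i-we_i)\|\le3e^{-t}\quad\text{for all }w\in\mathbb D .
\end{equation}
Since $\|\Gamma^+\|\le e^{t/2}$, it follows that
\[
\|P_\Lambda(\y_i-a_i)\|=\big\|\Gamma^+\langle P(w)(\y_i-we_i)\rangle\big\|\le3e^{-t/2}\le e^{-h}.
\]

It remains to bound $|J|$. We have
\[
\big\langle\|(I_n-P_\Lambda)P(w)\|_{\rm HS}^2\big\rangle=\tr\big((I_n-P_\Lambda)\Gamma\big)\le ne^{-t/2}.
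\]
By Markov's inequality, $\|(I_n-P_\Lambda)P(w)\|\le\sqrt{2n}\,e^{-t/4}\le e^{-t/8}$ on a set $E\subseteq\mathbb D$ of area at least $\pi\rho^2/2$.

Let $w\in E$. The vectors orthogonal to all $\y_j-we_j$, $j\notin J$, form a space of dimension at least $|J|$. Let $v$ be a unit vector in this space. Since $T\cap J=\emptyset$, we have $P(w)v=v$, and therefore $\dist(v,\Lambda)\le e^{-t/8}$. By \eqref{small}, we also have
\[
\|(\Y^*-\bar wI_n)v\|\le3\sqrt n\,e^{-t}\le e^{-t/8}.
\]
Lemma \ref{l4}, applied to $\Y^*$ and the set $\{\bar w:w\in E\}$, gives $|J|\le128h\dim\Lambda/t$. Q.e.d.

\section*{Appendix A}

\noindent{\bf Proof of Proposition \ref{p1}.} Fix $k$ and write $\x_k=(\xi_1,\ldots,\xi_n)$. Let $A$ be Hermitian with real part $(a_{jl})$. Since $\x_k$ is real,
\begin{equation}\label{qf}
\x_k^*A\x_k-\tr A=\sum_ja_{jj}(\xi_j^2-1)+2\sum_j\xi_j\sum_{l<j}a_{jl}\xi_l .
\end{equation}

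(a) By $4$-wise independence, the variables $\xi_j^2-1$ and $\xi_j\xi_l$, $l<j$, are orthogonal. So, for $\|A\|\le1$,
\[
\e R_k(A)^2\le C\|A\|_{\rm HS}^2\max_j\e\xi_j^4=o(n^2/\log^8n).
\]
Chebyshev's inequality gives the limit relation in $(\mathrm B1)$. The bound on $\max_k\|\x_k\|$ holds with $K=2$ by Markov's inequality.

(b) Let $p=2+\gamma/2$ and work conditionally on $\cF_{k-1}$, so that $A=\Pi$ is fixed. For martingale differences $Z_j$ and $r\ge2$, Burkholder's and Minkowski's inequalities give $\|\sum_jZ_j\|_{L_r}^2\le C_r\sum_j\|Z_j\|_{L_r}^2$. With $r=2p$ and H\"older's inequality, this yields
\[
\Big\|\xi_j\sum_{l<j}a_{jl}\xi_l\Big\|_{L_p}^2\le C\sum_{l<j}a_{jl}^2 .
\]
Both sums over $j$ in \eqref{qf} are martingales. Taking $r=p$, we get $\|R_k(\Pi)\|_{L_p}^2\le C\|\Pi\|_{\rm HS}^2\le Cd$. Markov's inequality now gives $(\mathrm B2)$ with $\kappa=\gamma/4$. Q.e.d.

\medskip
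\noindent{\bf Proof of Proposition \ref{p2}.} The bound on $\e\|\Y_n\|_{\rm HS}^2$ is clear. Fix $k$ and $\delta\in[1/\log^4n,1/2]$, and condition on all columns except the $k$-th. This fixes a projection $\Pi$ of rank at least $\delta n$ and a vector $a$. Apply Fact 5 to the real part of $\Pi$. For large $n$, it gives a set $S$ with $|S|\ge\delta n/5$ such that $\|\Pi v\|^2\ge\delta\|v\|^2/4$ for all real $v$ supported on $S$.

Condition also on $X_{jk}$, $j\notin S$. Regard $\|\Pi(\y_k-a)\|$ as a function of $(X_{jk})_{j\in S}\in\bR^S$, and let $(v_j)_{j\in S}$ be its minimizer. If $\|\Pi(\y_k-a)\|\le\delta^K$, then the triangle inequality gives
\[
\sum_{j\in S}(X_{jk}-v_j)^2\le16\delta^{2K-1}n .
\]
Choose $K$ so large that $4^{K-1}\ge160/c^3$. Then at most $c|S|/2$ indices $j\in S$ can satisfy $|X_{jk}-v_j|>c$.

Each of these inequalities has probability at least $c$ given all other entries. So their number stochastically dominates a binomial variable with parameters $|S|$ and $c$. By Chernoff's bound, $Q_{\Y_n}(\delta n,\delta^K)\le e^{-c\delta n/40}$, and $(\mathrm B3)$ follows. Q.e.d.

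\section*{Appendix B}

\noindent{\bf Proof of Lemma \ref{l1}.} We have $\tr(\Sigma_kB)\ge d/K$, so $R_k(B)\le K\varepsilon\tr(\Sigma_kB)$. Moreover, $|v^*\x_k|^2\le K+\varepsilon d\le2\varepsilon d$ and $\|Bb\|^2\le b^*Bb$. Hence
\[
2|\x_k^*Bb|\le2\sqrt{2\varepsilon d}\,\sqrt{b^*Bb}\le\sqrt{2K\varepsilon}\,(d/K+b^*Bb).
\]
The relative error is therefore at most $K\varepsilon+\sqrt{2K\varepsilon}\le2\sqrt{K\varepsilon}$. Q.e.d.

\medskip
\noindent{\bf Proof of Lemma \ref{l2}.} Let $M=\Y-zI_n$ have columns $m_i$, and let $M_i$ be $M$ without its $i$-th column. Put $B_i=\eta^2(M_iM_i^*+\eta^2I_n)^{-1}$. By Fact 1,
\[
N(M,\eta)\le2\eta^2\tr(M^*M+\eta^2I_n)^{-1}=2\sum_{i=1}^n\frac{\eta^2}{\eta^2+m_i^*B_im_i}.
\]
Let $\Pi_i$ be the spectral projection of $M_iM_i^*$ for $[0,\eta^2]$. It is a function of the columns other than the $i$-th, and $m_i^*B_im_i\ge\|\Pi_im_i\|^2/2$. Since $MM^*-M_iM_i^*$ is positive semi-definite, $\mathrm{rank}\,\Pi_i\ge N(M,\eta)$. Separating the cases $N(M,\eta)<d$ and $N(M,\eta)\ge d$, we obtain
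\[
N(M,\eta)\le d+2\sum_{i=1}^nI(\mathrm{rank}\,\Pi_i\ge d,\ \|\Pi_im_i\|\le r)+\frac{4n\eta^2}{r^2}.
\]
Now take expectations. Q.e.d.

\medskip
\noindent{\bf Proof of Lemma \ref{l3}.} The coefficients of $F$ span a space of dimension $m\le2n$. By Fact 3, we can write $F=\sum_{l=1}^mf_lv_l$, where $\|v_l\|=1$ and the $f_l$ are nonzero scalar polynomials of degree at most $n$ with $|f_l|\le\|F\|$. Remove the discs of radius $8n^2\rho$ centred at the roots of the $f_l$. Their total area is at most $Cn^6\rho^2=Cn^{-14}$. For any remaining $z$ and $|w-z|\le\rho$, factoring $f_l$ gives
\[
\Big|\frac{f_l(w)}{f_l(z)}-1\Big|\le\Big(1+\frac1{8n^2}\Big)^n-1\le\frac1{4n}.
\]
Thus $\|F(w)-F(z)\|\le\sum_l|f_l(z)|/(4n)\le\|F(z)\|/2$. Q.e.d.

\medskip
\noindent{\bf Proof of Lemma \ref{l4}.} Let $l=\dim\Lambda$, and let $A_\Lambda$ be the operator $P_\Lambda A$ acting on $\Lambda$. For $w\in E$ and a unit vector $v$ of the corresponding subspace, we have $\|P_\Lambda v\|\ge1/2$ and
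\[
\|(A_\Lambda-w)P_\Lambda v\|\le e^{-s}+\|A-wI_n\|e^{-s}\le4e^{h-s}.
\]
Hence $m\le l$, and at least $m$ singular values of $A_\Lambda-w$ are at most $8e^{h-s}$. The others are at most $3e^h$. Therefore
\[
|\det(A_\Lambda-w)|\le e^{-ms}(8e^h)^l\quad\text{for all }w\in E .
\]
The discs of radius $\rho/(2\sqrt n)$ centred at the eigenvalues of $A_\Lambda$ have total area less than $\rho^2$, so they do not cover $E$. At an uncovered point $w\in E$, we have $|\det(A_\Lambda-w)|\ge(\rho/(2\sqrt n))^l$. It follows that $ms\le l\log(16\sqrt n\,e^h/\rho)\le16hl$. Q.e.d.

\section*{Appendix C}

The following facts are standard.

\smallskip
\noindent{\bf Fact 1.} Let $A'=[A,v]$ be obtained from an $n\times m$ matrix $A$ by adding a column. Let $P$ be the projection onto the orthogonal complement of the range of $A$. For $\eta>0$, put $B=\eta^2(AA^*+\eta^2I_n)^{-1}$. Then $B-P$ and $I_n-B$ are positive semi-definite,
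\[
\frac{\det(A'^*A'+\eta^2I_{m+1})}{\det(A^*A+\eta^2I_m)}=\eta^2+v^*Bv,\quad\text{and}\quad\det(A'^*A')=\|Pv\|^2\det(A^*A).
\]
The last diagonal entry of $(A'^*A'+\eta^2I_{m+1})^{-1}$ equals $1/(\eta^2+v^*Bv)$.

\smallskip
\noindent{\bf Fact 2.} The matrix $\wedge^jA$ of $j\times j$ minors of $A$ satisfies $\|\wedge^jA\|=s_1(A)\cdots s_j(A)$. If $A$ is square, then any $j$ of its eigenvalues satisfy
\[
|\lambda_1\cdots\lambda_j|\le\sum_{|S|=j}\det(A_S^*A_S)^{1/2},
\]
where $A_S$ consists of the columns of $A$ indexed by $S$.

\smallskip
\noindent{\bf Fact 3} (Auerbach's lemma). Every finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm one.

\smallskip
\noindent{\bf Fact 4.} For an $n\times n$ matrix $A$ and a smooth compactly supported $f$,
\[
\int f\,d\mu_A=\frac1{2\pi n}\int_\bC\Delta f(z)\log|\det(A-zI_n)|\,d^2z .
\]
If $\|A\|\le e^h$, and $h$ and $\zeta$ are as in Theorem \ref{t3}, then $\e\log^2|\det(A-\zeta I_n)|\le Cn^2h^2$.

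\smallskip
\noindent{\bf Fact 5} (restricted invertibility, \cite{SS}). Let $A$ be a real symmetric positive semi-definite $n\times n$ matrix with $\|A\|\le1$. There is $S\subseteq[n]$ with $|S|\ge\lfloor\tr A/4\rfloor$ such that $v^\top Av\ge\|v\|^2\tr A/(4n)$ for all real $v$ supported on $S$.

\medskip
\noindent{\bf Proof of Fact 1.} By the Schur complement formula, the ratio of determinants is $\eta^2+v^*(I_n-A(A^*A+\eta^2I_m)^{-1}A^*)v$. By the singular value decomposition, the matrix in this quadratic form equals $B$, lies between $P$ and $I_n$, and tends to $P$ as $\eta\to0$. The last claim is Cramer's rule. Q.e.d.

\medskip
\noindent{\bf Proof of Fact 2.} The first claim follows from the singular value decomposition. The product $\lambda_1\cdots\lambda_j$ is an eigenvalue of $\wedge^jA$, so its modulus is at most the sum of the norms of the columns of $\wedge^jA$. By the Cauchy--Binet formula, these norms are $\det(A_S^*A_S)^{1/2}$. Q.e.d.

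\medskip
\noindent{\bf Proof of Fact 4.} Write $\log|\det(A-zI_n)|=\sum_j\log|\lambda_j-z|$. The first claim is Green's formula. For the second, note that $|\lambda_j-\zeta|\le2e^h$ and that the density of $\zeta$ is at most one. So $\e\log^2|\lambda_j-\zeta|\le Ch^2$ for each $j$. Q.e.d.

\end{document}
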